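\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tinv}{t_{\mathrm{inv}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
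\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title[Noisy oscillators on expanders]{Noisy oscillators on expander graphs mix rapidly at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Identical Kuramoto oscillators on a good expander graph synchronize from almost every initial state.
This says nothing about the time that they need, nor about the effect of noise.
We show that the noisy Kuramoto model on such a graph has no metastable states at any noise level.
On $n$ vertices and at every inverse temperature $\beta>0$, its relaxation time is $O(\beta n)$.
At low temperature this bound is sharp, the relaxation time modulo global rotations is independent of $n$, and the mixing time from the worst initial state has order $n$ for each fixed $\beta$.
The bounds on the relaxation times hold for the Langevin dynamics of the $O(N)$ model for every $N\geq2$, including the classical Heisenberg model.
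The degree may be bounded: the results apply to random $d$-regular graphs and Ramanujan graphs with $d$ a large constant, as well as to $G(n,p)$ with $p\geq(1+\varepsilon)(\log n)/n$.
\end{abstract}

\maketitle

\section{Introduction}

Fireflies, pacemaker cells and electrical generators keep a common rhythm although each of them is constantly disturbed.
The standard model for this phenomenon is that of Kuramoto~\cite{Kur}, to which Sakaguchi~\cite{Sak} added noise.
Let $G=(V,E)$ be a graph with $n$ vertices, adjacency matrix $A$ and average degree $d$.
In a rotating frame, the phases of identical oscillators on $G$ satisfy
\begin{equation}\label{eq:kuramoto}
 \mathrm d\theta_x=-\frac1d\sum_{y\in V}A_{x,y}\sin(\theta_x-\theta_y)\dd t+\sqrt{2/\beta}\dd W_x,\qquad x\in V,
\end{equation}
where the $W_x$ are independent Brownian motions and $\beta$ is the inverse temperature.

It costs little to let the oscillators take values in a sphere of any dimension.
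For $N\geq2$ and $z\in(\Sph^{N-1})^V$, put
\[
 \cE(z)=\frac1{2d}\sum_{x,y\in V}A_{x,y}(1-z_x\cdot z_y),
\]
and consider the diffusion $z(t)$ with generator $\beta^{-1}\Delta-\nabla\cE\cdot\nabla$.
When $N=2$ this is \eqref{eq:kuramoto}.
It is reversible with respect to the Gibbs measure $\mu\propto e^{-\beta\cE(z)}\dd z$, which is known as the XY model for $N=2$, the classical Heisenberg model for $N=3$, and the $O(N)$ model in general.

Without noise, the basic question is whether $\cE$ has a local minimum other than the synchronized states.
Abdalla, Bandeira, Kassabov, Souza, Strogatz, and Townsend~\cite{ABKSST} proved that it has none on a sufficiently good expander.
They deduced that $G(n,p)$ is globally synchronizing above the connectivity threshold, as Ling, Xu, and Bandeira~\cite{LXB} had conjectured, and they asked how long synchronization takes.

With noise, the question becomes whether there are \emph{metastable states}, that is, regions of the state space that trap the system for a very long time.
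A strict spurious local minimum produces one when $\beta$ is large, but the absence of local minima does not exclude them.
At fixed $\beta$ and large $n$, a typical state has energy of order $n$, and barriers may be created by entropy.
Moreover, if the degree is bounded, then a positive proportion of the oscillators have disordered neighborhoods at all times, and there is no mean-field limit to compare with.
The following quantities detect metastability.

\begin{definition}[Relaxation and mixing times]
The \emph{relaxation time} $\trel$ is the inverse of the spectral gap, that is, the smallest number such that
\begin{equation}\label{eq:poincare}
 \Var_\mu f\leq \trel\,\beta^{-1}\,\EE_\mu|\nabla f|^2
\end{equation}
for all smooth $f$.
We write $\tinv$ for the smallest such number when $f$ is required to be invariant under the global rotations $z\mapsto(Oz_x)_{x\in V}$, $O\in SO(N)$.
The \emph{mixing time} $\tmix$ is the first time at which, for every initial state, the law of $z(t)$ is within $1/4$ of $\mu$ in total variation.
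\end{definition}

We prove that good expanders have no metastable states at any temperature.
For random graphs, this reads as follows.

\begin{theorem}\label{thm:random}
Let $G$ be either $G(n,p)$ with $p\geq(1+\varepsilon)(\log n)/n$ and $\varepsilon>0$ fixed, or a uniformly random $d$-regular graph with $d$ a sufficiently large constant.
There are constants $C$ and $\beta_0$ such that, with high probability, the noisy Kuramoto model on $G$ satisfies
\[
 \trel\leq C\beta n\qquad\text{for all }\beta>0,
\]
and also
\[
 \tinv\leq C\beta,\qquad \beta n/C\leq\tmix\leq C\beta^2n\qquad\text{for all }\beta\geq\beta_0 .
\]
\end{theorem}

This contrasts with the Ising model, whose Glauber dynamics on the same graphs needs exponential time to mix at low temperature.

\subsection{Proof overview}

We split the adjacency matrix into a rank-one part and a remainder of small norm, and linearize both with auxiliary Gaussian variables, following Bauerschmidt and Bodineau~\cite{BB}.
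This produces a \emph{mean field} $\varphi\in\RR^N$ and a \emph{local field} $Y_x\in\RR^N$ at each vertex.
Given these fields, the oscillators are independent.

At bounded $\beta$, the local fields have a log-concave law given $\varphi$, and a perturbative estimate shows that $|\varphi|$ has a unimodal law, even at the phase transition.
At large $\beta$ two obstacles appear.
First, the model conditioned on a small value of $|\varphi|$ resembles a spin glass.
We avoid analyzing it by means of a Hardy inequality, which says that the full dynamics does not linger among incoherent states.
Second, convexity fails at each vertex where $Y_x$ is close to $0$, and these \emph{defects} have positive density.

The heart of the paper is the proof that defects do not persist (Proposition~\ref{prop:peierls}).
A standard Peierls argument does not apply, because the interaction contracts in $\ell^2$ but not in $\ell^\infty$.
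The effects of distant fluctuations on a vertex are small only because they cancel.
Gaussian concentration would capture this cancellation if the trajectory were a Lipschitz function of the noise, but perturbations are strongly amplified at the defects.
Our \emph{deletion argument} breaks this circle.
We assume that any $m>2k$ given space-time cells are unlikely to be all defective.
We show that, with very high probability, one can then set aside $2k$ defects in such a way that the remaining ones amplify nothing that is visible from $k$ given cells.
Concentration now gives the bound for these $k$ cells, and we conclude by downward induction on $k$.

\subsection{Notation}

We write $\one$ for the all-ones vector, $\one_S$ for an indicator, and $\preceq$ for the Loewner order.
For a matrix $H$, we denote by $\|H\|$ its operator norm and by $|H|$ the matrix of the absolute values of its entries.
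Matrices indexed by $V$ act on $(\RR^N)^V$ coordinate by coordinate.
The Euclidean norm of a vector $v$ is $|v|$, and $e$ is the first basis vector of $\RR^N$.
Integrals over spheres are taken with respect to the uniform probability measure.
With $w_x=\deg(x)/d$, the \emph{order parameter} of a state $z$ is
\[
 m=m(z)=\frac1n\sum_{x\in V}w_xz_x .
\]
Thus $|m|\leq1$, with equality exactly at the synchronized states.
The letters $c$ and $C$ denote positive constants that depend only on $N$ and on the parameter $\Lambda$ introduced next.

\subsection{Main results}

We use the notion of expansion from~\cite{ABKSST}, together with a bound on the degrees.

\begin{definition}
A graph with average degree $d>0$ is an \emph{$(\alpha,\Lambda)$-expander} if all its degrees lie in $[d/\Lambda,\Lambda d]$ and
$\|A-(d/n)\one\one^\top\|\leq\alpha d$.
\end{definition}

\begin{theorem}\label{thm:main}
For all $N\geq2$ and $\Lambda\geq1$ there are $\alpha_0>0$, $\beta_0\geq2$ and $C$ such that the following holds on every $(\alpha_0,\Lambda)$-expander with $n$ vertices.
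\begin{enumerate}
\item For every $\beta>0$, we have $\trel\leq C\beta n$ and $\tinv\leq C\beta\sqrt n$.
\item For every $\beta\geq\beta_0$, we have $\trel\geq\beta n/C$ and $\tinv\leq C\beta$.
\end{enumerate}
\end{theorem}

At low temperature, then, the only slow motion is the diffusion of the common direction of the oscillators.
The theorem also bounds the time to synchronize, with no exceptional set of initial states.

\begin{corollary}\label{cor:time}
In the setting of Theorem~\ref{thm:main}, and after increasing $C$, the following hold.
\begin{enumerate}
\item For every $\beta>0$, we have $\tmix\leq C\beta(1+\beta)n^2$.
\item If $\beta\geq\beta_0$, then for every initial state and every $t\geq C\beta^2n$,
\[
 \EE|m(z(t))|^2\geq1-C(\log\beta)/\beta .
\]
\item If $N=2$ and $\beta\geq\beta_0$, then $\beta n/C\leq\tmix\leq C\beta^2n$.
\end{enumerate}
\end{corollary}

\begin{remark}
For a fixed graph, a spurious local minimum that is strict modulo rotations makes $\trel$ grow exponentially in $\beta$~\cite{HKS}.
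Theorem~\ref{thm:main} is therefore a positive-temperature counterpart of the theorem of~\cite{ABKSST}, under a hypothesis of the same form.
We make no attempt to compute $\alpha_0$.
\end{remark}

\subsection{Related work}

The noiseless model on random graphs was studied in~\cite{LXB,KST,ABKSST,JMS}.
McRae~\cite{McR} showed that $\alpha<1/3$ suffices for a regular expander to be globally synchronizing, while Carvallo, Groisman, and Mitsche~\cite{CGM} showed that random cubic graphs are not globally synchronizing.
For $N\geq3$, every connected graph is globally synchronizing, by a theorem of Markdahl, Thunberg, and Gon\c calves~\cite{MTG}.
Landscape results of this kind can be converted into mixing bounds when $\beta$ is at least a power of $n$, as in the work of Li and Erdogdu~\cite{LE}.

At fixed temperature, the complete graph is well understood.
Bertini, Giacomin, and Poquet~\cite{BGP} found that the common phase diffuses on the time scale $n$.
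Becker and Menegaki~\cite{BM} determined the order of the spectral gap of the mean-field $O(N)$ model at and below the critical temperature.
Coppini~\cite{Cop} described the empirical measure over long times on graph sequences that approach the complete graph.

On sparse graphs, the general results require weak interaction~\cite{BB,AKV,LL}.
Bauerschmidt, Bodineau, and Dagallier~\cite{BBD1,BBD2} separate the top eigenvector of an expander from the rest of its spectrum, and our decomposition is taken from their work.
In~\cite{BBD2} they obtain log-Sobolev inequalities above the critical temperature for double-well spins on random graphs of diverging degree.
In our normalization, such spectral arguments stop when $\beta$ is of order $1/\alpha$.
On cycles, the low-temperature relaxation time is exponential in $\beta$ when $N=2$, for topological reasons; see Cosco and Shapira~\cite{CS} and Caputo, Ott, and Shapira~\cite{COS}.
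For sampling algorithms for the XY model that rely on combinatorial representations instead of the dynamics, see Miao~\cite{Miao}.
We know of no earlier polynomial bound at all temperatures for the Langevin dynamics of an $O(N)$ model on bounded-degree expanders.

For discrete spins on random regular graphs, there has been much progress on mixing within one phase~\cite{GSS,PS,GS}.
In particular, Gheissari, Sly, and Sohn~\cite{GSS} control space-time clusters of minority spins.
Our defects play a similar role, but they sit in a background of continuous fluctuations, which is the source of the difficulty described above.

\subsection{Outline}

Section~\ref{sec:prelim} introduces the auxiliary fields and proves the Hardy inequality.
Section~\ref{sec:deletion} contains the deletion argument.
In Section~\ref{sec:mean} we study the mean field and prove Theorem~\ref{thm:main}.
Corollary~\ref{cor:time} is proved in Section~\ref{sec:time}, and Theorem~\ref{thm:random} in Section~\ref{sec:random}.

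\section{Preliminaries for the noisy Kuramoto model on a graph}\label{sec:prelim}

Let $K=A/d$, so that $w=K\one$, and put $R=K-ww^\top/n$.
Then $R\one=0$.
Writing $K=\one\one^\top/n+K'$ with $\|K'\|\leq\alpha_0$, we have for $v\perp\one$ that
$\langle v,Rv\rangle=\langle v,K'v\rangle-\langle v,K'\one\rangle^2/n$.
Hence $\|R\|\leq\alpha_0+\alpha_0^2\leq\alpha$, where from now on $\alpha=2\alpha_0$.
The only properties of the symmetric matrix $K$ that we use are
\begin{equation}\label{eq:K}
 \Lambda^{-1}\leq w_x\leq\Lambda,\qquad \sum_xw_x=n,\qquad \sum_y|K_{x,y}|\leq\Lambda,\qquad \|R\|\leq\alpha .
\end{equation}
In particular, the proofs allow weighted and signed edges.
The energy can be written as
\begin{equation}\label{eq:energy}
 \cE(z)=\tfrac n2(1-|m|^2)-\tfrac12\langle z,Rz\rangle .
\end{equation}
We shall work with $\Gamma=R+2\alpha\,\Id$, which satisfies
\begin{equation}\label{eq:Gamma}
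 \alpha\,\Id\preceq\Gamma\preceq3\alpha\,\Id,\qquad \Gamma\one=2\alpha\one,\qquad \sum_y|\Gamma_{x,y}|\leq3\Lambda .
\end{equation}
Throughout, $\beta_0$ is chosen large in terms of $N$ and $\Lambda$, and afterwards $\alpha$ is chosen small in terms of $N$, $\Lambda$ and $\beta_0$.

\subsection{A single oscillator}

We begin with a standard one-dimensional inequality.

\begin{lemma}\label{lem:1d}
Let $e^{-U}$ be a probability density on an interval containing $t_*$.
Suppose that for every $t\neq t_*$, the mass lying beyond $t$, on the side opposite to $t_*$, is at most $\ell e^{-U(t)}$.
Then $\Var g\leq4\ell^2\,\EE(g')^2$ for every bounded smooth $g$.
\end{lemma}

\begin{proof}
Assume $g(t_*)=0$.
Writing $g(t)^2=\int_{t_*}^t2gg'$ and exchanging the integrals gives $\EE g^2\leq2\ell\,\EE|gg'|$.
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:single}
For every $y\in\RR^N$, the probability measure proportional to $e^{y\cdot z}\dd z$ on $\Sph^{N-1}$ satisfies $\Var f\leq40\,\EE|\nabla f|^2$.
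\end{lemma}

\begin{proof}
For $N=2$, the angle from $y$ has a unimodal density on $[-\pi,\pi]$ with mode $0$, so Lemma~\ref{lem:1d} applies with $\ell=\pi$.
For $N\geq3$, the polar angle $\vartheta\in[0,\pi]$ has density proportional to $e^{|y|\cos\vartheta}\sin^{N-2}\vartheta$.
This is unimodal, because $(N-2)\cos\vartheta-|y|\sin^2\vartheta$ changes sign once.
The remaining coordinate is independent of $\vartheta$ and uniform on $\Sph^{N-2}$, whose Poincar\'e constant is at most $1$.
The claim follows by tensorization, as $4\pi^2<40$.
\end{proof}

Let $\psi(\kappa)=\log\int e^{\kappa e\cdot z}\dd z$ and $\Psi(y)=\psi(|y|)$.
All derivatives of $\Psi$ of positive order are bounded, since they are cumulants of a bounded random vector.
An oscillator with law proportional to $e^{\beta y\cdot z}\dd z$ has mean
$\Phi(y)=\nabla\Psi(\beta y)$ and covariance matrix $\beta^{-1}D\Phi(y)$.
The product formula for Bessel functions~\cite[\S15.41]{Wat} gives $e^{\psi(\kappa)}=\prod_{l\geq1}(1+\kappa^2/j_l^2)$, where the $j_l$ are the positive zeros of $J_{N/2-1}$.
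Therefore
\begin{equation}\label{eq:bessel}
 -\Big(\frac{\psi'(\kappa)}{\kappa}\Big)'=\sum_{l\geq1}\frac{4\kappa}{(j_l^2+\kappa^2)^2},
\end{equation}
and so $\psi''(\kappa)\leq\psi'(\kappa)/\kappa\leq\min\{1,1/\kappa\}$.
The matrix $D\Phi(y)$ has eigenvalue $\beta\psi''(\beta|y|)$ in the direction of $y$, and $\psi'(\beta|y|)/|y|$ in the orthogonal directions.
We conclude that
\begin{equation}\label{eq:DPhi}
 0\preceq D\Phi(y)\preceq\lambda(y)\,\Id,\qquad\text{where }\lambda(y)=\min\{\beta,1/|y|\}.
\end{equation}
By distinguishing whether or not $|y'-y|\leq|y|/2$, we also get
\begin{equation}\label{eq:secant}
 |\Phi(y')-\Phi(y)|\leq\min\{\beta,4/|y|\}\,|y'-y|\qquad\text{for all }y,y'.
\end{equation}
Finally, Laplace's method shows that $\psi'(\kappa)\to1$ and $\psi''(\kappa)=O(\kappa^{-2})$ as $\kappa\to\infty$.

\subsection{Incoherent states are not traps}

In the noiseless theory, incoherent equilibria are shown to be unstable by pushing all oscillators towards a common point~\cite{LXB,MTG}.
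The same vector fields give an inequality at positive temperature.

\begin{lemma}[Hardy inequality]\label{lem:hardy}
If $\beta\geq\beta_0$, then every smooth $f$ satisfies
\[
 \EE_\mu f^2\leq8\beta^{-1}\EE_\mu|\nabla f|^2+6\,\EE_\mu\big[f^2\one_{\{|m|\geq1/4\}}\big].
\]
\end{lemma}

\begin{proof}
Let $\xi$ be a smooth vector field and $u=\diver\xi-\beta\,\xi\cE$, so that $\EE_\mu[\xi F]=-\EE_\mu[uF]$ for all smooth $F$.
Expanding $\EE_\mu(\xi f+uf/2)^2\geq0$ and taking $F=uf^2$, we find
\begin{equation}\label{eq:ground}
 \EE_\mu(\xi f)^2\geq\EE_\mu\big[f^2(u^2/4+\xi u/2)\big]\geq\tfrac12\EE_\mu[f^2\,\xi u].
\end{equation}
For $1\leq i\leq N$, let $\xi_i$ be the vector field whose component at $x$ is $n^{-1/2}(e_i-(e_i\cdot z_x)z_x)$, where $e_i$ is the $i$th basis vector, and let $u_i$ be the associated function.
Then $\sum_i(\xi_if)^2=n^{-1}|\sum_x\nabla_xf|^2\leq|\nabla f|^2$.

Write $c_{xy}=z_x\cdot z_y$.
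We have $\diver\xi_i=-(N-1)n^{-1/2}\sum_xe_i\cdot z_x$ and $\xi_ic_{xy}=n^{-1/2}(1-c_{xy})\,e_i\cdot(z_x+z_y)$.
Differentiating once more,
\[
 \sum_i\xi_i(\diver\xi_i)=-(N-1)^2,\qquad \sum_i\xi_i\xi_ic_{xy}=\frac2n(1-c_{xy})(N-2-c_{xy}).
\]
Now apply $K=ww^\top/n+R$ to the vectors $(z_x)_x$ and $(z_xz_x^\top)_x$.
A symmetric $N\times N$ matrix of trace one has squared Frobenius norm at least $1/N$, so
\[
 \frac1n\sum_{x,y}K_{x,y}c_{xy}\leq|m|^2+\alpha,\qquad \frac1n\sum_{x,y}K_{x,y}c_{xy}^2\geq\frac1N-\alpha .
\]
Consequently,
\[
 \beta^{-1}\sum_i\xi_iu_i\geq N-2+\frac1N-(N-1)|m|^2-N\alpha-\frac{(N-1)^2}\beta .
\]
We may assume that $N\alpha+(N-1)^2/\beta\leq3/16$.
The right-hand side is then at least $1/4$ when $|m|<1/4$, and at least $-5/4$ everywhere.
Summing \eqref{eq:ground} over $i$ completes the proof.
\end{proof}

\subsection{The mean field and the local fields}

Sample $z$ from $\mu$.
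Given $z$, let $\varphi\in\RR^N$ be Gaussian with mean $m$ and covariance $(\beta n)^{-1}\Id$.
Given $z$ and $\varphi$, let $Y\in(\RR^N)^V$ be Gaussian with mean $w\varphi+\Gamma z$ and covariance $\beta^{-1}\Gamma$, where $w\varphi=(w_x\varphi)_x$.
By \eqref{eq:energy}, the joint density is proportional to
\[
 \exp\Big(-\frac{\beta n}2|\varphi|^2-\frac\beta2\big\langle Y-w\varphi,\Gamma^{-1}(Y-w\varphi)\big\rangle+\beta\langle Y,z\rangle\Big).
\]
Given $Y$ and $\varphi$, the $z_x$ are thus independent, with laws proportional to $e^{\beta Y_x\cdot z_x}\dd z_x$.
The density of $\varphi$ is proportional to $e^{-\beta n|\varphi|^2/2}Z(|\varphi|)$, where
\[
 Z(\phi)=\int\exp\Big(\frac\beta2\langle z,\Gamma z\rangle+\beta n\phi\,e\cdot m\Big)\dd z .
\]
The normalized integrand is the law of $z$ given $\varphi=\phi e$.
We write $\EE_\phi$, $\PP_\phi$ and $\Var_\phi$ for expectation, probability and variance conditional on $\varphi=\phi e$.

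Under $\PP_\phi$, the law of $Y$ is the reversible measure of the diffusion
\begin{equation}\label{eq:Y}
 \mathrm dY=\big(-Y+w\phi e+\Gamma\Phi(Y)\big)\dd t+\sqrt{2/\beta}\,\Gamma^{1/2}\dd W,
\end{equation}
where $\Phi$ acts at each vertex and $W$ is a standard Brownian motion in $(\RR^N)^V$.
This diffusion is elliptic, with a smooth Lipschitz drift, and so it converges to its reversible measure from every starting point.
Let $\cL$ be its generator and $\cD(u)=\beta^{-1}\EE_\phi\langle\nabla u,\Gamma\nabla u\rangle$ its Dirichlet form.
Put $\|u\|_*^2=\EE_\phi u^2+\cD(u)$, summed over the components if $u$ is vector-valued.

The next lemma uses the method of Helffer and Sj\"ostrand~\cite{HS}.
It replaces pointwise convexity by an inequality between quadratic forms.

\begin{lemma}\label{lem:HS}
Suppose that for every $x\in V$ and every smooth compactly supported function $u$ of $Y$,
\begin{equation}\label{eq:form}
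 \EE_\phi\big[\lambda(Y_x)u^2\big]\leq(6\alpha)^{-1}\|u\|_*^2 .
\end{equation}
Then every smooth function $f$ of $z$ satisfies
\begin{equation}\label{eq:condP}
 \Var_\phi f\leq80\,\EE_\phi|\nabla f|^2,
\end{equation}
and moreover
\begin{equation}\label{eq:varm}
 \beta n\Var_\phi(e\cdot m)\leq\frac{2\Lambda^2}n\sum_x\EE_\phi\big[e\cdot D\Phi(Y_x)e\big].
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be a smooth compactly supported function of $Y$, and put $v=\Gamma^{1/2}\nabla F$ and $\tilde v=\Gamma\nabla F$.
In the coordinates $\Gamma^{-1/2}Y$, the process \eqref{eq:Y} is a Langevin diffusion whose potential has Hessian $\Id-\Gamma^{1/2}D\Phi\,\Gamma^{1/2}$.
The integrated Bochner formula~\cite{BGL} and \eqref{eq:DPhi} give
\[
 \beta\,\EE_\phi(\cL F)^2=\|v\|_*^2-\sum_x\EE_\phi\big[\tilde v_x\cdot D\Phi(Y_x)\tilde v_x\big]\geq\|v\|_*^2-\sum_x\EE_\phi\big[\lambda(Y_x)|\tilde v_x|^2\big].
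\]
By \eqref{eq:form} and \eqref{eq:Gamma}, the last sum is at most $(6\alpha)^{-1}\|\tilde v\|_*^2\leq\frac12\|v\|_*^2$.
Hence $\beta\,\EE_\phi(\cL F)^2\geq\sum_x\EE_\phi[\lambda(Y_x)|\tilde v_x|^2]$.

The operator $\cL$ is essentially self-adjoint on such functions $F$, and its kernel consists of the constants~\cite{BGL}.
So the functions $\cL F$ are dense among the centered functions in $L^2$.
For bounded smooth $g$, it follows that
\begin{align}
 \Var_\phi g&=\sup_F\Big\{2\,\EE_\phi[-g\cL F]-\EE_\phi(\cL F)^2\Big\}\notag\\
 &\leq\beta^{-1}\sup_{\tilde v}\sum_x\EE_\phi\big[2\nabla_xg\cdot\tilde v_x-\lambda(Y_x)|\tilde v_x|^2\big]
 \leq\beta^{-1}\sum_x\EE_\phi\frac{|\nabla_xg|^2}{\lambda(Y_x)} .\label{eq:weighted}
\end{align}

Take $g=\EE_\phi[f\mid Y]$, for which $\nabla_xg=\beta\Cov(f,z_x\mid Y)$.
Apply Lemma~\ref{lem:single} to the function $z_x\mapsto\EE_\phi[f\mid z_x,Y]$.
Together with \eqref{eq:DPhi} and the Cauchy--Schwarz inequality, this gives
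$|\nabla_xg|^2\leq40\beta\lambda(Y_x)\,\EE_\phi[|\nabla_xf|^2\mid Y]$.
Thus $\Var_\phi g\leq40\,\EE_\phi|\nabla f|^2$.
By tensorization of Lemma~\ref{lem:single}, the same bound holds for $\EE_\phi\Var(f\mid Y)$.
This proves \eqref{eq:condP}.

For $f=e\cdot m$, we have $\EE_\phi\Var(f\mid Y)=\beta^{-1}n^{-2}\sum_xw_x^2\,\EE_\phi[e\cdot D\Phi(Y_x)e]$.
Also, $\nabla_xg=(w_x/n)D\Phi(Y_x)e$ and $|D\Phi\,e|^2\leq\lambda\,(e\cdot D\Phi\,e)$.
So \eqref{eq:weighted} bounds $\Var_\phi g$ by the same expression, and \eqref{eq:varm} follows.
\end{proof}

If $\beta\leq\beta_0$, then \eqref{eq:form} holds for every $\phi$, simply because $\lambda\leq\beta_0\leq(6\alpha)^{-1}$.
Our next task is to prove it at low temperature.

\section{The deletion argument}\label{sec:deletion}

In this section $\beta\geq\beta_0$ and $\phi\geq1/4$.
We fix the constants
\[
 a=\frac1{8\Lambda},\qquad L=\frac4a,\qquad\eta=\frac a{48\Lambda},\qquad\tau=\frac{a\eta}{8\sqrt N},\qquad\rho=\frac\tau{64},
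\]
and we put
\[
 \zeta=\exp\Big(-\frac{\rho^2\beta}{4\alpha}\Big).
\]
Let $b_x=(w_x\phi+2\alpha)e$, so that $|b_x|\geq2a$.
By \eqref{eq:Gamma}, equation \eqref{eq:Y} can be written as
\begin{equation}\label{eq:Yb}
 \mathrm dY=\big(b-Y+\Gamma(\Phi(Y)-\one e)\big)\dd t+\sqrt{2/\beta}\,\Gamma^{1/2}\dd W .
\end{equation}
We start from $Y(0)=b$, and denote probability and expectation for this process by $\PP$ and $\EE$.
As the noise is additive, $Y$ is a continuous function of the path $W$.

Fix a horizon $T>0$.
For integers $0\leq j\leq T$, the $j$th \emph{layer} is the interval $T_j=[j,j+1)\cap[0,T]$, and a \emph{cell} is a pair $(x,j)$ with $x\in V$.
The cell $(x,j)$ is \emph{defective} if $\sup_{t\in T_j}|Y_x(t)-b_x|\geq a$.
Let $\cB$ be the random set of defective cells.
On all other cells we have $|Y_x|\geq a$.

\begin{proposition}\label{prop:peierls}
For every $T$ and every set $\Sigma$ of cells, $\PP(\Sigma\subseteq\cB)\leq\zeta^{|\Sigma|}$.
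\end{proposition}

The proof rests on two lemmas.
The first is a weighted form of the deletion method of Janson and Ruci\'nski~\cite{JR}.
Note that its hypothesis on $\cB$ concerns only large sets.

\begin{lemma}[Deletion lemma]\label{lem:deletion}
Let $k\geq1$, and suppose that $\PP(J\subseteq\cB)\leq\zeta^{|J|}$ whenever $|J|>2k$.
Let $\omega(J)\geq0$ be deterministic weights on the nonempty sets of cells, with
\begin{equation}\label{eq:omega}
 \sum_J\omega(J)\zeta^{|J|/2}\leq\tfrac12 .
\end{equation}
Then, with probability at least $1-\zeta^{k+1/2}$, there is a set $\cS\subseteq\cB$ such that
\begin{equation}\label{eq:S}
 |\cS|\leq2k\qquad\text{and}\qquad\sum_{J\subseteq\cB\setminus\cS}\omega(J)\leq1 .
\end{equation}
\end{lemma}

\begin{proof}
Fix an outcome $\cB$ for which there is no such $\cS$.
Draw sets $J_1,J_2,\dots$ in turn, choosing $J_i$ among the nonempty subsets of $\cB\setminus(J_1\cup\dots\cup J_{i-1})$ with probability proportional to $\omega$.
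Stop as soon as the union has more than $2k$ elements.
Every normalizing sum exceeds $1$, so a given sequence is drawn with probability at most $\prod_i\omega(J_i)$.
Therefore
\[
 \sum_{l\geq1}\ \sum_{J_1,\dots,J_l}\one_{\{J_1\cup\dots\cup J_l\subseteq\cB\}}\prod_{i=1}^l\omega(J_i)\geq1,
\]
where the inner sum runs over disjoint nonempty sets of total size at least $2k+1$.
The expectation of the left-hand side is at most $\zeta^{k+1/2}\sum_{l\geq1}2^{-l}$, by \eqref{eq:omega}.
Markov's inequality finishes the proof.
\end{proof}

The second lemma is deterministic.
It compares two solutions of \eqref{eq:Yb}, and makes an assumption on the defects of only one of them.

\begin{lemma}[Stability lemma]\label{lem:stability}
For every set $\Sigma$ of $k\geq1$ cells, there are weights $\omega$ satisfying \eqref{eq:omega} with the following property.
Let $Y$ be driven by a path $W$ whose set $\cB$ of defective cells has a subset $\cS$ satisfying \eqref{eq:S}.
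Let $Y'$ be driven by $W+\int_0^\cdot u(s)\dd s$, where $\|u\|_{L^2[0,T]}\leq\rho\sqrt{k\beta/\alpha}$.
Then
\[
 \sum_{(x,j)\in\Sigma}\ \sup_{t\in T_j}|Y'_x(t)-Y_x(t)|\leq\tau k .
\]
\end{lemma}

\begin{proof}
Put $\delta=Y'-Y$ and $\cB'=\cB\setminus\cS$.
We write
\[
 \Phi(Y'_x(t))-\Phi(Y_x(t))=Q_x(t)\delta_x(t)+\sigma_x(t)
\]
as follows.
On the cells of $\cS$, take $Q_x=0$, so that $|\sigma_x|\leq2$.
On the other cells, take $\sigma_x=0$ and let $Q_x$ be the $N\times N$ matrix that sends $\delta_x$ to the left-hand side and vanishes on $\delta_x^\perp$.
By \eqref{eq:secant}, we have $\|Q_x\|\leq L$ outside $\cB$ and $\|Q_x\|\leq\beta$ on $\cB'$.
We may assume that $L\leq\beta$.
With $Q$ the block-diagonal matrix of the $Q_x$,
\[
 \dot\delta=-\delta+\Gamma Q\delta+g,\qquad\delta(0)=0,\qquad\text{where }g=\Gamma\sigma+\sqrt{2/\beta}\,\Gamma^{1/2}u .
\]
The source has norm $\|g\|_{L^2[0,T]}\leq(6\sqrt2\,\alpha+\sqrt6\,\rho)\sqrt k$, which is at most $\tau\sqrt k/13$ for small $\alpha$.
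It therefore suffices to prove that for every choice of times $t_{x,j}\in T_j$,
\begin{equation}\label{eq:goal}
 \sum_{(x,j)\in\Sigma}|\delta_x(t_{x,j})|\leq13\sqrt k\,\|g\|_{L^2[0,T]} .
\end{equation}

\smallskip\noindent\textbf{Step 1 (Expansion over layers).}
Let $P(t,s)$ be the propagator of $\dot v=\Gamma Q(t)v$, so that
\[
 \delta(t)=\int_0^te^{-(t-s)}P(t,s)g(s)\dd s .
\]
For $s\in T_i$ and $t\in T_j$, we have $P(t,s)=P_j\cdots P_i$, where $P_l$ is the propagator across $T_l\cap[s,t]$.
Write $P_l=P_l^0+P_l^1$, where $P_l^0$ is the propagator obtained by replacing $Q_x$ with $0$ on the defective cells.
The Dyson series shows that
\begin{equation}\label{eq:opnorm}
 \|P_l^0\|\leq e^{3\alpha L},\qquad\|P_l^1\|\leq2e^{3\alpha\beta}.
\end{equation}
In the last layer we evaluate row $x$ at its own time $t_{x,j}$, and we set this row to zero if $t_{x,j}<s$ or $(x,j)\notin\Sigma$.
This only inserts a diagonal projection in front of each integrand of the Dyson series, so \eqref{eq:opnorm} remains valid.

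We also need entrywise bounds.
Put $H_0=\exp(L|\Gamma|)$ and $H=\exp(2\beta|\Gamma|)$.
These matrices are symmetric and nonnegative, and their row sums are at most $h_0=e^{3\Lambda L}$ and $h=e^{6\Lambda\beta}$, respectively.
Let $\Pi_l$ be the diagonal projection onto $\{y:(y,l)\in\cB'\}$.
The norm of the $(x,y)$ block of $P_l^0$ is at most $(H_0)_{x,y}$.
By Duhamel's formula, the norm of the $(x,y)$ block of $P_l^1$ is at most
\[
 \big(e^{L|\Gamma|}\,\beta|\Gamma|\,\Pi_l\,e^{\beta|\Gamma|}\big)_{x,y}\leq(H\Pi_lH)_{x,y}.
\]

Now expand the product $P_j\cdots P_i$.
Its terms are indexed by the set $I\subseteq\{i,\dots,j\}$ of layers in which $P_l^1$ is chosen.
With $r=j-i+1$, call a term \emph{tame} if $|I|\leq r/(4\beta)$, and \emph{wild} otherwise.
Let $g_i=\|g\|_{L^2(T_i)}$, and note that $\int_{T_i}|g|\leq g_i$.

\smallskip\noindent\textbf{Step 2 (Tame terms).}
The indicator of being tame is at most $e^{r/4-\beta|I|}$.
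By \eqref{eq:opnorm}, the norms of the tame terms add up to at most
\[
 e^{r/4}\big(e^{3\alpha L}+2e^{(3\alpha-1)\beta}\big)^r\leq e^{r/2},
\]
since $\alpha$ is small and $\beta$ is large.
Moreover $e^{-(t-s)}\leq e^{2-r}$.
Hence the tame contribution to $(\delta_x(t_{x,j}))_x$ has Euclidean norm at most $\sum_{i\leq j}e^{2-(j-i+1)/2}g_i$.
We have $\sum_{r\geq1}e^{2-r/2}<12$.
By Young's convolution inequality and the Cauchy--Schwarz inequality, the tame terms contribute at most $12\sqrt k\,\|g\|_{L^2}$ to \eqref{eq:goal}.

\smallskip\noindent\textbf{Step 3 (The weights).}
Let $M_{j,i,I}$ be the product, over $l=j,\dots,i$, of $H\Pi_lH$ if $l\in I$ and of $H_0$ otherwise.
It bounds the corresponding term entrywise, and its column sums are at most $h_0^rh^{2|I|}$.
Put $\Theta=h^2(8h_0)^{4\beta}$.
A wild term has $r<4\beta|I|$, and so
\begin{equation}\label{eq:wild}
 \Theta^{-|I|}h_0^rh^{2|I|}\leq8^{-r}.
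\end{equation}
Define
\[
 s_{j,i,I}=\sum_{x:(x,j)\in\Sigma}(M_{j,i,I}\one)_x,\qquad\Omega=\frac1k\sum_{(j,i,I)\text{ wild}}\Theta^{|I|}s_{j,i,I}.
\]
Expand each $\Pi_l$ as a sum of coordinate projections.
This gives $\Omega=\sum_{J\subseteq\cB'}\omega(J)$, where the weights $\omega(J)\geq0$ do not depend on $\cB'$, and where each $J$ arising from $(j,i,I)$ has $|J|=|I|\geq1$.
These are our weights.

The sum in \eqref{eq:omega} is the value of $\Omega$ when every $\Pi_l$ is replaced by $\zeta^{1/2}\Id$.
Since $\log\Theta\leq C\beta$, we have $\zeta^{1/2}\leq\Theta^{-2}$ for small $\alpha$, uniformly in $\beta$.
There are at most $2^r$ sets $I$ for each pair $(j,i)$.
So \eqref{eq:wild} bounds the sum in \eqref{eq:omega} by $\sum_{r\geq1}2^r8^{-r}=1/3$, as required.

\smallskip\noindent\textbf{Step 4 (Wild terms).}
For a nonnegative vector $v\in\RR^V$, the Cauchy--Schwarz inequality gives
\[
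 \sum_{x:(x,j)\in\Sigma}(M_{j,i,I}v)_x\leq s_{j,i,I}^{1/2}\big(h_0^rh^{2|I|}\big)^{1/2}|v| .
\]
We apply this to $v=(|g_y(s)|)_y$, integrate over $s\in T_i$, and sum over the wild triples.
By the Cauchy--Schwarz inequality once more and \eqref{eq:wild}, the wild terms contribute to \eqref{eq:goal} at most
\[
 (k\Omega)^{1/2}\Big(\sum_i\sum_{r\geq1}2^r8^{-r}g_i^2\Big)^{1/2}\leq\sqrt k\,\|g\|_{L^2},
\]
because $\Omega\leq1$ by \eqref{eq:S}.
This proves \eqref{eq:goal}.
\end{proof}

We combine these lemmas with Borell's inequality~\cite{Bor}.
It states that if a set $\cA$ of Brownian paths has probability at least $1/2$, then with probability at least $1-e^{-r^2/2}$ there is a function $u$ with $\|u\|_{L^2}\leq r$ and $W+\int_0^\cdot u\in\cA$.
For $r=\rho\sqrt{k\beta/\alpha}$, the exceptional probability is $\zeta^{2k}$.

\begin{proof}[Proof of Proposition~\ref{prop:peierls}]
Consider the continuous function
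\[
 \chi(t)=\max_x\EE|\Phi(Y_x(t))-e| .
\]
We may assume that $1-\psi'(\beta_0a)\leq\eta/8$, which gives $\chi(0)\leq\eta/8$.
We prove the following claim: if $\chi\leq\eta$ on $[0,T]$, then the proposition holds with horizon $T$, and $\chi(T)\leq\eta/2$.
The claim implies that $\chi$ never reaches $\eta$, and hence proves the proposition for all $T$.

Suppose then that $\chi\leq\eta$ on $[0,T]$.
By \eqref{eq:Yb},
\[
 Y(t)-b=\sqrt{2/\beta}\int_0^te^{s-t}\,\Gamma^{1/2}\dd W(s)+\int_0^te^{s-t}\,\Gamma\big(\Phi(Y(s))-\one e\big)\dd s .
\]
Each coordinate of the first term is an Ornstein--Uhlenbeck process with variance at most $3\alpha/\beta$.
The expected supremum of this term over a cell is therefore at most $C\sqrt{\alpha/\beta}\leq a/8$.
For the second term, we bound $e^{s-t}$ by $\min\{1,e^{s-j}\}$ when $t\in T_j$, and find an expected supremum of at most $6\Lambda\eta=a/8$.
So for any set $\Sigma$ of $k$ cells, the variable
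\[
 F=\sum_{(x,j)\in\Sigma}\ \sup_{t\in T_j}|Y_x(t)-b_x|
\]
has mean at most $ak/4$.
The event $\cA=\{F\leq ak/2\}$ thus has probability at least $1/2$.

We now use downward induction on $k$.
There is nothing to prove when $k$ exceeds the number of cells.
Let $|\Sigma|=k\geq1$, and assume the proposition for all larger sets.
Apply Lemma~\ref{lem:deletion} to the weights of Lemma~\ref{lem:stability}, and Borell's inequality to $\cA$.
Outside an event of probability at most $\zeta^{k+1/2}+\zeta^{2k}\leq\zeta^k$, Lemma~\ref{lem:stability} yields
\[
 F\leq ak/2+\tau k<ak .
\]
This is incompatible with $\Sigma\subseteq\cB$, and the induction is complete.

It remains to bound $\chi(T)$.
Fix $x$, and let $\Sigma$ consist of the cell containing $(x,T)$.
For $2\leq i\leq N$, the law of $Y$ is invariant under reflection of the $i$th coordinate of $\RR^N$.
Hence both events $\{\pm e_i\cdot Y_x(T)\leq0\}$ have probability at least $1/2$.
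We repeat the previous argument with these events in place of $\cA$.
It shows that with probability at least $1-2N\zeta$, the cell is not defective and $|e_i\cdot Y_x(T)|\leq\tau$ for all $i\geq2$.
In that case $e\cdot Y_x(T)\geq a$, so the angle between $Y_x(T)$ and $e$ is at most $\tau\sqrt N/a=\eta/8$.
Also $|\Phi(Y_x(T))|\geq1-\eta/8$.
We obtain $\chi(T)\leq\eta/4+4N\zeta\leq\eta/2$, which proves the claim.
\end{proof}

\begin{corollary}\label{cor:form}
If $\beta\geq\beta_0$ and $\phi\geq1/4$, then \eqref{eq:form} holds, and $\PP_\phi(|Y_x|<a)\leq\zeta$ for all $x$.
\end{corollary}

\begin{proof}
If $|Y_x(t)|<a$, then the cell containing $(x,t)$ is defective.
The second assertion follows by letting $t\to\infty$.

For the first, let $U(Y)=\beta\one_{\{|Y_x|<a\}}$.
We may assume that $e^\beta\zeta\leq1$.
For integer $T$, Proposition~\ref{prop:peierls} gives
\[
 \EE\exp\Big(\int_0^TU(Y(t))\dd t\Big)\leq\EE\prod_{j=0}^{T-1}\big(1+e^\beta\one_{\{(x,j)\in\cB\}}\big)\leq(1+e^\beta\zeta)^T\leq2^T .
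\]
Let $u$ be smooth and compactly supported, with $\EE_\phi u^2=1$.
The law of $Y(1)$ has a continuous positive density, and the Feynman--Kac semigroup $e^{t(\cL+U)}$ is self-adjoint and preserves positivity.
So, for some $c_u>0$ independent of $T$, the left-hand side is at least
\[
 c_u\,\EE_\phi\big[u\,e^{(T-1)(\cL+U)}u\big]\geq c_u\exp\big((T-1)(\EE_\phi[Uu^2]-\cD(u))\big),
\]
where we used the spectral theorem and Jensen's inequality.
Letting $T\to\infty$ shows that $\EE_\phi[Uu^2]\leq\|u\|_*^2$.
Since $\lambda(Y_x)\leq a^{-1}+U$ and $a^{-1}+1\leq(6\alpha)^{-1}$, we obtain \eqref{eq:form}.
\end{proof}

\section{The mean field}\label{sec:mean}

We now know that \eqref{eq:condP} and \eqref{eq:varm} hold whenever $\beta\leq\beta_0$ or $\phi\geq1/4$.
What remains is the one-dimensional law of $|\varphi|$, whose density is proportional to $\phi^{N-1}e^{-\beta n\phi^2/2}Z(\phi)$.

\subsection{Low temperature}

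\begin{lemma}\label{lem:low}
If $\beta\geq\beta_0$ and $\phi\geq1/4$, then $\beta n\Var_\phi(e\cdot m)\leq1/2$.
\end{lemma}

\begin{proof}
Let $y^\perp$ denote the component of $y$ orthogonal to $e$.
The formulas for the eigenvalues of $D\Phi$ give
\[
 e\cdot D\Phi(y)e\leq\beta\one_{\{|y|<a\}}+a^{-1}\sup_{\kappa\geq\beta_0a}\kappa\psi''(\kappa)+a^{-3}|y^\perp|^2 .
\]
We take $y=Y_x$, take expectations, and average over $x$.
The first term contributes at most $\beta\zeta\leq4\alpha/\rho^2$, by Corollary~\ref{cor:form}.
The second is at most $1/(8\Lambda^2)$ if $\beta_0$ is large.
Given $z$, the vector $Y-w\phi e$ is Gaussian with mean $\Gamma z$ and covariance $\Gamma/\beta$, so the third term contributes at most $a^{-3}(9\alpha^2+3N\alpha/\beta)$.
For small $\alpha$ the total is at most $1/(4\Lambda^2)$, and \eqref{eq:varm} completes the proof.
\end{proof}

\subsection{Bounded inverse temperature}

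This range contains the phase transition.
We show that the free energy is close to that of independent oscillators up to its fourth derivative.

\begin{lemma}\label{lem:high}
Let $\beta\leq\beta_0$.
The law of $t=\beta|\varphi|$ satisfies $\Var g\leq Cn^{-1/2}\,\EE(g')^2$ for every bounded smooth $g$.
\end{lemma}

\begin{proof}
Put $F(t)=\log Z(t/\beta)$ and $F_0(t)=\sum_x\psi(w_xt)$.
Both are smooth even functions.
We first prove that
\begin{equation}\label{eq:C4}
 |F^{(4)}(t)-F_0^{(4)}(t)|\leq C\alpha^{1/6}n\qquad\text{for all }t .
\end{equation}
For $\phi=t/\beta$, the process $X=\beta(Y-w\phi e)$ obtained from \eqref{eq:Y} satisfies
\[
 \mathrm dX=\big(-X+\beta\Gamma\nabla\Psi(X+twe)\big)\dd s+\sqrt{2\beta}\,\Gamma^{1/2}\dd W,
\]
where $s$ now denotes time.
We run it from $X(0)=0$, with the same Brownian motion for all $t$.
Then $X(s)$ is smooth in $t$, and
\[
 f_s(t):=\sum_xw_x\,\EE\big[\partial_1\Psi(X_x(s)+tw_xe)\big]\longrightarrow F'(t)\qquad\text{as }s\to\infty .
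\]
We use the normalized norms $\|v\|_p=(n^{-1}\sum_x|v_x|^p)^{1/p}$.
By \eqref{eq:Gamma} and the Riesz--Thorin theorem, $\beta\Gamma$ has norm at most $C\alpha^{1/3}$ on $\ell^p$ for $2\leq p\leq6$.
Denote derivatives in $t$ by primes, and put $B=X'+we$.
Each of $X'$, $X''$ and $X'''$ vanishes at $s=0$ and solves an equation of the form
\[
 \dot v=-v+\beta\Gamma(\nabla^2\Psi\,v+\sigma).
\]
The respective sources $\sigma$ are $\nabla^2\Psi\,we$, then $\nabla^3\Psi[B,B]$, and finally $\nabla^4\Psi[B,B,B]+3\nabla^3\Psi[B,X'']$.
The derivatives of $\Psi$ are bounded and $\alpha$ is small.
So the inequalities of Gr\"onwall and H\"older give successively, for all $s$,
\[
 \|X'\|_6\leq C\alpha^{1/3},\qquad\|X''\|_3\leq C\alpha^{1/3},\qquad\|X'''\|_2\leq C\alpha^{1/3}.
\]
The equation for $X$ itself gives $\EE\|X\|_2\leq C\alpha^{1/6}$.
By the chain rule, it follows that $|f_s'''-F_0^{(4)}|\leq C\alpha^{1/6}n$.
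This bound passes to the pointwise limit through third finite differences, which proves \eqref{eq:C4}.

An even function $D$ satisfies $(D'/t)'=t^{-2}\int_0^tsD'''(s)\dd s$, and so $|(D'/t)'|\leq t\sup|D^{(4)}|$.
Put $t_0=3\beta_0+N$.
By \eqref{eq:bessel}, we have $-(F_0'/t)'\geq cnt$ on $(0,t_0]$.
By \eqref{eq:C4}, the same holds for $F$, with a smaller $c$, once $\alpha$ is small.

Write the density of $t$ as $e^{-U}$.
Then $U'(t)=tq(t)$, where
\[
 q(t)=\frac n\beta-\frac{F'(t)}t-\frac{N-1}{t^2},\qquad q'(t)\geq cnt+\frac2{t^3}\quad\text{on }(0,t_0].
\]
Since $F'\leq n$, we have $U'\geq n$ on $[t_0,\infty)$.
Thus $q$ has a unique zero $t_*$, and $t_*<t_0$.
We claim that $|U'(t)|\geq c\sqrt n\,|t-t_*|$ on $(0,t_0]$.
For $t\geq t_*/2$, this follows from $q'(s)\geq c\sqrt n/s$.
For $t<t_*/2$, integrating $q'$ gives $|U'(t)|\geq c(ntt_*^2+1/t)\geq c\sqrt n\,t_*$.
Hence $e^{-U}$ is unimodal, and $|U'|\geq cn^{1/4}$ at distance at least $n^{-1/4}$ from the mode.
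Lemma~\ref{lem:1d} therefore applies with $\ell=Cn^{-1/4}$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $f$ be invariant under rotations.
Its conditional mean and variance given $\varphi$ then depend only on $\phi=|\varphi|$.
The function $g(\phi)=\EE_\phi f$ satisfies $g'(\phi)=\beta n\Cov_\phi(f,e\cdot m)$, and so
\begin{equation}\label{eq:gprime}
 g'(\phi)^2\leq\beta^2n^2\,\Var_\phi(e\cdot m)\,\Var_\phi f .
\end{equation}

\smallskip\noindent\textbf{Case 1 ($\beta<\beta_0$).}
Since $|\nabla(e\cdot m)|^2\leq\Lambda/n$, inequality \eqref{eq:condP} gives $\Var_\phi(e\cdot m)\leq80\Lambda/n$.
By \eqref{eq:gprime}, the derivative of $g$ with respect to $t=\beta\phi$ has square at most $Cn\Var_\phi f$.
Lemma~\ref{lem:high} and \eqref{eq:condP} now yield
\[
 \Var_\mu f=\EE\Var(f\mid\varphi)+\Var g\leq C\sqrt n\,\EE\Var(f\mid\varphi)\leq C\sqrt n\,\EE_\mu|\nabla f|^2 .
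\]
Thus $\tinv\leq C\beta\sqrt n$.

\smallskip\noindent\textbf{Case 2 ($\beta\geq\beta_0$).}
Let $\cA=\{|\varphi|\geq1/4\}$, and subtract a constant from $f$ so that $\EE[f\mid\cA]=0$.
By Lemma~\ref{lem:low}, we have $(\log Z)''=\beta^2n^2\Var_\phi(e\cdot m)\leq\beta n/2$ on $[1/4,\infty)$.
Conditionally on $\cA$, the negative logarithm of the density of $|\varphi|$ therefore has second derivative at least $\beta n/2$.
The Brascamp--Lieb inequality~\cite{BGL}, \eqref{eq:gprime} and Lemma~\ref{lem:low} give
\[
 \Var(g\mid\cA)\leq\frac2{\beta n}\EE[(g')^2\mid\cA]\leq\EE[\Var(f\mid\varphi)\mid\cA].
\]
Hence $\EE[f^2\one_\cA]\leq160\,\EE_\mu|\nabla f|^2$, by \eqref{eq:condP}.
Given $z$, the vector $\varphi-m$ is symmetric, so $\PP(\cA\mid z)\geq1/2$ whenever $|m|\geq1/4$.
It follows that
\[
 \EE_\mu\big[f^2\one_{\{|m|\geq1/4\}}\big]\leq320\,\EE_\mu|\nabla f|^2 .
\]
Lemma~\ref{lem:hardy} now gives $\Var_\mu f\leq C\,\EE_\mu|\nabla f|^2$, that is, $\tinv\leq C\beta$.

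\smallskip
For a general function $f$, let $\bar f(z)$ be the average of $f(Oz)$ over $O\in SO(N)$.
Then $\Var_\mu f=\Var_\mu\bar f+\EE_\mu(f-\bar f)^2$ and $\EE_\mu|\nabla\bar f|^2\leq\EE_\mu|\nabla f|^2$.
The rotation in a coordinate plane of $\RR^N$ is generated by a vector field on $(\Sph^{N-1})^V$ of length at most $\sqrt n$.
The Poincar\'e inequality on the compact connected group $SO(N)$ therefore gives $\EE_\mu(f-\bar f)^2\leq Cn\,\EE_\mu|\nabla f|^2$.
So $\trel\leq\tinv+C\beta n\leq C\beta n$ for all $\beta$.

For the lower bound, take $f=1$ in Lemma~\ref{lem:hardy}.
This gives $\mu(|m|\geq1/4)\geq1/6$, and so $\EE_\mu|m|^2\geq1/96$.
On the other hand, $\EE_\mu m=0$ and $\sum_i|\nabla(e_i\cdot m)|^2\leq N\Lambda/n$.
Applying \eqref{eq:poincare} to the coordinates of $m$ shows that $\trel\geq\beta n/(96N\Lambda)$.
\end{proof}

\section{Application: synchronization and mixing times}\label{sec:time}

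\begin{proof}[Proof of Corollary~\ref{cor:time}]
Conjugating the generator by $e^{\beta\cE/2}$ turns it into
$\beta^{-1}\Delta+\frac12\Delta\cE-\frac\beta4|\nabla\cE|^2$.
We have $|\cE|\leq Cn$ and $|\Delta\cE|\leq Cn$.
The kernel of $e^{\Delta}$ is a product of $n$ heat kernels on the sphere, and so is at most $C^n$.
By the Feynman--Kac formula, the law of $z(\beta)$ has density at most $e^{C(1+\beta)n}$ with respect to $\mu$, whatever the initial state.
Hence, for every $f$ with $|f|\leq1$ and all $t\geq\beta$,
\begin{equation}\label{eq:L2}
 |\EE f(z(t))-\EE_\mu f|\leq\exp\big(C(1+\beta)n-(t-\beta)/\trel\big).
\end{equation}
If $f$ is invariant under rotations, then $\trel$ may be replaced by $\tinv$.
Part (1) follows at once.

For part (2), inequality \eqref{eq:L2} reduces the problem to bounding $\EE_\mu(1-|m|^2)$.
Since $R\one=0$, we have $|\langle z,Rz\rangle|\leq\alpha\Lambda\sum_xw_x|z_x-m|^2=\alpha\Lambda n(1-|m|^2)$.
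So \eqref{eq:energy} gives $\cE\geq n(1-|m|^2)/4$.
Relative entropy is nonnegative, and therefore $\beta\,\EE_\mu\cE\leq-\log\int e^{-\beta\cE}\dd z$.
Restricting the integral to the states with $|z_x-e|\leq\beta^{-1/2}$ for all $x$, we bound the right-hand side by $Cn\log\beta$.
This proves (2).

For part (3), let $\overline W=n^{-1}\sum_xW_x$, which is independent of $W-\overline W\one$.
The drift in \eqref{eq:kuramoto} is invariant under rotations.
Hence $\theta(t)$ is obtained from the solution driven by $W-\overline W\one$ by a rotation through an independent Gaussian angle of variance $2t/(\beta n)$.
The law of $\theta(t)$ is thus within $\sum_{l\geq1}e^{-l^2t/(\beta n)}$ of its own rotational average in total variation.
The distance from that average to $\mu$ is attained on an invariant event, so it is controlled by \eqref{eq:L2} with $\tinv\leq C\beta$.
This gives $\tmix\leq C\beta^2n$.
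Finally, the standard test with an eigenfunction gives $\tmix\geq\trel\log2\geq\beta n/C$.
\end{proof}

\section{Application: Ramanujan graphs and random graphs}\label{sec:random}

A $d$-regular non-bipartite Ramanujan graph is a $(2\sqrt{d-1}/d,1)$-expander.
Theorem~\ref{thm:main} therefore applies to all such graphs once $d$ exceeds a constant that depends only on $N$.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
By Friedman's theorem~\cite{Fri}, for fixed $d\geq3$, a random $d$-regular graph is a $(3/\sqrt d,1)$-expander with high probability.

Now let $p\geq(1+\varepsilon)(\log n)/n$.
With high probability, $\|A-p\one\one^\top\|=O(\sqrt{np})$; see~\cite[Theorem~5.2]{LR}.
This also gives $d=np+O(\sqrt{np})$.
The Chernoff bound shows that a given vertex has degree at most $\delta np$ with probability at most $\exp(-(1-o(1))(1-\delta+\delta\log\delta)np)$.
This is $o(1/n)$ for a small enough $\delta=\delta(\varepsilon)$.
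Similarly, its degree exceeds $8np$ with probability $o(1/n)$.
Thus, with high probability, $G(n,p)$ is an $(\alpha,\Lambda)$-expander with $\Lambda=\Lambda(\varepsilon)$ and $\alpha\to0$.

In both cases, Theorem~\ref{thm:main} and Corollary~\ref{cor:time} apply.
\end{proof}

\section{Discussion and open questions}

The mixing time of order $n$ is forced by the slow drift of the common phase, but synchronization itself should be much faster.
We expect that at fixed $\beta\geq\beta_0$, the order parameter approaches its equilibrium modulus in time $O(\log n)$ from every initial state.
Our linear bound is what the spectral gap alone provides.
We also expect that $\tinv$ is bounded uniformly in $\beta\geq\beta_0$, where we prove $\tinv\leq C\beta$.

Our bounds deteriorate as the noise vanishes.
They do not settle the question in~\cite{ABKSST} about the synchronization time of the noiseless system from a random initial state.
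That question seems to require a different way of showing that trajectories do not pass very close to saddle points.

Finally, one may ask how much expansion is needed.
For $N=2$, cycles and random cubic graphs~\cite{CS,CGM} show that topological obstructions can occur, and it is natural to ask whether Theorem~\ref{thm:main} holds for regular graphs throughout McRae's range $\alpha<1/3$.
For $N\geq3$, the noiseless model synchronizes on every connected graph.
We do not know whether the relaxation time is then polynomial in $n$ and $\beta$ on every expander, or even on every connected graph.

\end{document}
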